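\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\UC}{UC}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Two-scale homogenization of mean curvature flow with forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

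\begin{document}

\begin{abstract}
We determine the large-scale behavior of the motion $V=-\kappa+g(x)+f$ in every dimension and for general initial data. Here $g$ is Lipschitz, periodic and of arbitrary sign, and $f$ is a constant driving force. Classical homogenization is known to fail for this motion. We prove that for all but countably many $f$ the rescaled solutions nevertheless have a strong two-scale limit, with an algebraic rate on average over $f$. The limit is the unique solution of a system of Hamilton--Jacobi inequalities, whose coefficients are head and tail speeds between periodic sets. For positive forcing we deduce a limit shape theorem. Examples in $\RR^3$ show that the head of the front obeys no closed equation, and that at an exceptional force even weak convergence can fail.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns sets $\Omega_\e(t)\subset\RR^n$, $n\ge2$, whose boundaries have outward normal velocity
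\begin{equation}\label{law}
V=-\e\kappa+g(x/\e)+f .
\end{equation}
The mean curvature $\kappa$ is positive on convex sets, and $f\in\RR$ is a uniform driving force. The only assumption on the medium is that
\begin{equation}\label{H}
g:\RR^n\to\RR\ \text{ is Lipschitz continuous and $\ZZ^n$-periodic.}\tag{H}
\end{equation}
The motion is defined through singularities by the viscosity solution $u^\e=u_f^\e$ of the level set equation
\begin{equation}\label{pde}
u^\e_t=\mathscr F_f(\e D^2u^\e,Du^\e,x/\e),\qquad u^\e(\cdot,0)=u_0\in\UC(\RR^n),
\end{equation}
where $\UC$ stands for uniformly continuous, $\widehat p=p/|p|$, and
\[
\mathscr F_f(X,p,z):=\tr\{(I-\widehat p\otimes\widehat p)X\}+(g(z)+f)|p| .
\]
The problem is to find the limit of $u^\e$ as $\e\to0$.

\medskip

Classical homogenization means that $u^\e$ converges locally uniformly. Lions and Souganidis \cite{LS} established it when $(g+f)^2-(n-1)|Dg|$ has a positive lower bound; see \cite{Jang} for a rate. Caffarelli and Monneau \cite{CM} proved it for all positive forcings in the plane. Small and laminar forcings are treated in \cite{DKY,CLS,CN}. In general it fails, because the front grows fingers of macroscopic length. This happens for sign-changing forcings in the plane \cite{CLS} and for positive ones when $n\ge3$ \cite{CM}.

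Gao and Kim \cite{GK} asked what can be said in that case. For positive forcing they showed that a planar front with normal $\nu$ has a head speed $\overline s(\nu)$ and a tail speed $\underline s(\nu)$. For general data they showed that the upper and lower relaxed limits of $u^\e$ satisfy
\begin{equation}\label{GKineq}
u^\star_t\le\overline s(-\widehat{Du^\star})|Du^\star|,\qquad (u_\star)_t\ge\underline s(-\widehat{Du_\star})|Du_\star| .
\end{equation}
When the two speeds differ, these are only bounds. They do not locate the head or the tail of a curved front, and they give no information on the region in between. They also leave open whether $u^\e$ has a limit in any sense, even for a front that starts from a ball.

\medskip

Our first result is that a limit exists, provided it is allowed to depend on the position $y\in\TT^n=\RR^n/\ZZ^n$ in the period cell.

\begin{theorem}[Section \ref{sec:hom}]\label{main1}
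Assume \eqref{H} and let $u_0\in\UC(\RR^n)$. There are an at most countable set $\mathcal E\subset\RR$ and functions $U_f(x,y,t)$ on $\RR^n\times\TT^n\times[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] If $f\notin\mathcal E$, then for every $q<\infty$, locally uniformly in $t$,
\[
u_f^\e(x,t)-U_f(x,x/\e,t)\to0\quad\text{in }L^q_{\rm loc}(\RR^n)\quad\text{as }\e\to0 .
\]
In particular $u^\e_f$ converges weakly to $\int_{\TT^n}U_f\,dy$.
\item[(b)] If $f\notin\mathcal E$, then the head and the tail converge locally uniformly:
\[
\max_{x+\e[0,1]^n}u_f^\e(\cdot,t)\to\esssup_yU_f(x,y,t),\qquad
\min_{x+\e[0,1]^n}u_f^\e(\cdot,t)\to\essinf_yU_f(x,y,t).
\]
\item[(c)] If $u_0$ is Lipschitz, then for all $\Lambda>0$, $x\in\RR^n$ and $t\ge\e$,
\[
\int_{-\Lambda}^{\Lambda}\big|u_f^\e(x,t)-U_f(x,x/\e,t)\big|\,df\le C(n,g,\Lambda)\Lip(u_0)\,t\,\Big(\frac\e t\Big)^{\frac1{n+9}} .
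\]
\end{enumerate}
One set $\mathcal E$, depending only on $g$, serves all $u_0$ that have a limit in $[-\infty,\infty]$ as $|x|\to\infty$.
\end{theorem}

The last statement covers all compact initial fronts. Part (a) is strong two-scale convergence in the sense of \cite{Allaire}, along the whole family $\e\to0$.

\medskip

The limit is determined by planar problems. Given periodic sets $A\subset B$, consider the front that equals $B$ behind a plane and $A$ ahead of it. Its head and tail speeds define Hamiltonians $\overline H_{A,B}$ and $\underline H_{A,B}$ (Definition \ref{def:H}). For a function $U(x,y,t)$ put
\[
\overline U_A(x,t):=\sup_{y\notin A}U(x,y,t),\qquad \underline U_B(x,t):=\inf_{y\in B}U(x,y,t).
\]
The effective system, made precise in Definition \ref{def:sol}, is
\begin{equation}\label{E}
\begin{cases}
\mathscr F_f(D^2_yU,D_yU,y)=0,\\
\partial_t\overline U_A\le\overline H_{A,B}(D\overline U_A)&\text{where }\overline U_A>\overline U_B,\\
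\partial_t\underline U_B\ge\underline H_{A,B}(D\underline U_B)&\text{where }\underline U_B<\underline U_A,\\
U(x,y,0)=u_0(x).
\end{cases}\tag{E}
\end{equation}
The first line says that on the small scale the front is a periodic surface with $\kappa=g+f$. For $(A,B)=(\emptyset,\RR^n)$ the next two lines are \eqref{GKineq}. Imposed for all pairs, they give uniqueness.

\begin{theorem}[Propositions \ref{existence}, \ref{comparison}]\label{main2}
For every $f$ the system \eqref{E} has a largest subsolution $U_f^+$ and a smallest supersolution $U_f^-$. If $f\notin\mathcal E$, then $U_f^+=U_f^-=U_f$ for almost every $y$. Thus, up to null sets of $y$, the limit $U_f$ is the only function that agrees with both a subsolution and a supersolution.
\end{theorem}

For positive forcing, expanding fronts have an asymptotic shape.

\begin{theorem}[Section \ref{sec:shape}]\label{main3}
For all but countably many $f$ with $m_0:=\min g+f>0$ there is a compact set $\mathcal K\subset\RR^n$ with the following property. If $\Omega_1(0)$ is compact and contains a ball of radius $2(n-1)/m_0$, then $\Omega_1(t)/t\to\mathcal K$ in the Hausdorff distance as $t\to\infty$.
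\end{theorem}

The last theorem shows that the system cannot be replaced by scalar equations for the head and the tail, and that the set $\mathcal E$ cannot be removed. Both examples have positive forcing, so they lie in the setting of \cite{GK}.

\begin{theorem}[Section \ref{sec:non}]\label{main4}
Let $n=3$.
\begin{enumerate}
\item[(a)] There is a smooth positive periodic $g$ such that the following holds for all $f\in[0,1]$. The maps $u_0\mapsto u^\star(\cdot,t)$ do not form a semigroup. For $u_0=-|x|$ the function $u^\star$ does not solve $u_t=\overline s(-\widehat{Du})|Du|$. The shape $\mathcal K$ given by Theorem \ref{main3} is not convex.
\item[(b)] There are a positive $g$ satisfying \eqref{H}, a Lipschitz $u_0$ that is constant outside a ball, and $t>0$, such that for $f=0$ the functions $u^\e(\cdot,t)$ have no limit as $\e\to0$, even in the sense of distributions.
\end{enumerate}
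\end{theorem}

The medium in (b) is only Lipschitz, and we do not know whether convergence can fail for smooth $g$. The exponent in Theorem \ref{main1}(c) is not claimed to be optimal.

\medskip

{\bf Main difficulties and new ingredients}

\medskip

In this generality there are no correctors and no uniform continuity in $y$. Subadditivity controls the extreme points of a planar front, but not the intermediate states. We therefore compare $u^\e$ directly with $u^{\e'}$, without first identifying a limit.

The first ingredient is a finite model of the flow. Between the flows with forces $f$ and $f+\delta$ we insert a deterministic two-player game with $N=O(\delta^{-n})$ positions per period cell and moves of length $O(\delta^{-2})$. The extra force absorbs the rounding error at each step, so no error accumulates in time.

The second ingredient is that the value of any such game converges under hyperbolic scaling, with a rate polynomial in $N$ (Proposition \ref{twoscales}). At a contact point between the values at two scales, one player uses the optimal moves of the scale $\e$ and the other uses those of the scale $\e'$. Within $N$ moves the play closes a cycle in $\TT^n$. The unknown dependence on $y$ cancels around that cycle, which takes the place of a corrector. Monotonicity in $f$ then removes the gap $\delta$ outside a countable set.

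Several ideas come from earlier work. Local comparison principles for this equation appear in \cite{AC,GK,Feldman}, and perturbed equations are used in \cite{CM,Jang}. Fischer and Ingmanns \cite{FI} raise the force to control the propagation of influence, and use monotonicity in the force to discard exceptional values. They obtain a constant effective speed in isotropic random fields of sparse obstacles. Games for curvature flows, with vanishing step, were introduced in \cite{KS}. The use of cycles comes from mean payoff games \cite{EM}, and the exponent $1/3$ in Proposition \ref{twoscales} arises from the same balance as in \cite{CDI}. Finally, the speeds in \eqref{E} are analogous to Gal'perin's rates for one-dimensional monotone automata (see \cite{GT}), and to the speeds of propagating terraces \cite{DGM}. Giletti and Rossi \cite{GR} use terraces to study spreading in periodic reaction--diffusion equations with finitely many stable states. No such assumption on stationary states is made here.

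\medskip

{\bf Outline of the paper}

\medskip

Section \ref{sec:setup} introduces the two-scale solutions. Section \ref{sec:game} builds the game from a local comparison principle, whose proof is in the Appendix. Section \ref{sec:scales} contains the comparison between scales, and Section \ref{sec:hom} deduces Theorem \ref{main1}. The effective system is studied in Section \ref{sec:speeds}. Sections \ref{sec:shape} and \ref{sec:non} treat the limit shape and the examples.

\section{Two-scale solutions}\label{sec:setup}

\subsection{Setup}
We write $(z,s)$ for space and time at the scale $\e=1$. An \emph{$f$-subsolution} is a real-valued upper semicontinuous function on $\RR^n\times[0,\infty)$ with $u_s\le\mathscr F_f(D^2u,Du,z)$ for $s>0$ in the viscosity sense. The upper envelope of $\mathscr F_f$ is used where the gradient vanishes. Supersolutions are defined symmetrically. For $w\in\UC(\RR^n)$ let $S^f_sw$ be the solution with initial datum $w$. We use the comparison principle, the stability of relaxed limits, and the following standard facts \cite{GGIS,Giga,CM}.
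\begin{itemize}
\item $S^f_s$ is a semigroup of sup-norm contractions on $\UC(\RR^n)$, and $S_s^fw$ is nondecreasing in $w$ and in $f$. It commutes with integer translations, and with composition by nondecreasing uniformly continuous functions.
\item If $u$ is a subsolution, so is $\one_{\{u\ge\mu\}}$. If $v$ is a supersolution, so is $\one_{\{v>\mu\}}$.
\item The substitution $(u,g,f)\to(-u,-g,-f)$ exchanges subsolutions and supersolutions. We call this \emph{duality}.
\end{itemize}
In Sections \ref{sec:setup}--\ref{sec:speeds} all forces lie in a fixed, arbitrary bounded interval. Unless stated otherwise, $c$ and $C$ depend only on this interval, $n$ and $\|g\|_{C^{0,1}}$.

\begin{definition}
The \emph{two-scale solution} with datum $u_0$ is
\[
U^\e_f(x,y,t):=S^f_{t/\e}\big[u_0(x+\e(\,\cdot-y))\big](y).
\]
\end{definition}

\subsection{Properties}

\begin{lemma}\label{basic}
\begin{enumerate}
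\item[(i)] $U_f^\e$ is continuous, periodic in $y$ and nondecreasing in $f$, and $u_f^\e(x,t)=U_f^\e(x,x/\e,t)$.
\item[(ii)] For each $(x,t)$, the function $(z,s)\mapsto U_f^\e(x+\e z,z,t+\e s)$ is an $f$-solution.
\item[(iii)] There is a modulus $\omega$, independent of $\e$, $f$ and $y$, such that
\[
|U_f^\e(x,y,t)-U_f^\e(x',y,t')|\le\omega(|x-x'|+|t-t'|+\e).
\]
If $u_0$ is Lipschitz, one may take $\omega(h)=C\Lip(u_0)h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from scaling, periodicity and the identity $U_f^\e(x+\e z,z,t)=S^f_{t/\e}[u_0(x+\e\,\cdot)](z)$. For Lipschitz $w$, the barriers
\[
w(z_0)\pm\Lip(w)\big(\sqrt{1+|z-z_0|^2}+Cs\big)
\]
give $|S_s^fw-w|\le\Lip(w)(1+Cs)$. With the contraction property this proves (iii) for Lipschitz data. Every $u_0\in\UC(\RR^n)$ is a uniform limit of Lipschitz functions, which gives the general case.
\end{proof}

\section{Local comparison principle and a finite game}\label{sec:game}

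\subsection{The local comparison principle}
The following statement is proved in the Appendix.

\begin{proposition}[Local comparison]\label{LCP}
There are $c\in(0,\frac12]$ and $C\ge2$ such that the following holds for $0<\delta\le1$, with
\[
r:=c\delta,\qquad R:=C\delta^{-2}.
\]
Let $u$ be an $f$-subsolution, $v$ an $(f+\delta)$-supersolution, and $k\ge1$ an integer. If $|z_k-z_k'|\le2r$, then there are $z_0,z_0'$ with $|z_0-z_0'|\le r/4$ and $|z_0-z_k|\le(R-1)k$ such that
\[
u(z_0,0)\ge u(z_k,k),\qquad v(z_0',0)\le v(z_k',k).
\]
\end{proposition}

Going backward in time, the two points move closer together. This leaves room to round them to a grid.

\subsection{The game}
Fix $f$ and $\delta$. Let $m:=\lceil4\sqrt n/r\rceil$ and $\LL:=m^{-1}\ZZ^n$. Every point of $\RR^n$ is within $r/8$ of $\LL$, and $\LL/\ZZ^n$ has $N:=m^n\le C\delta^{-n}$ elements. For $y\in\LL$ write
\[
w^{[\rho]}(y):=\sup_{\overline B_\rho(y)}w,\qquad w_{[\rho]}(y):=\inf_{\overline B_\rho(y)}w .
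\]

\begin{definition}
For $y\in\LL$, let $\mathcal N(y)$ be the family of all sets
\[
\mathcal S_u:=\big\{\xi\in\LL:\ |\xi|\le R,\ \ u^{[r/2]}(y+\xi,0)\ge u^{[r]}(y,1)\big\},
\]
where $u$ ranges over the $f$-subsolutions. The \emph{game between the forces $f$ and $f+\delta$} is the operator
\[
\Phi w(y):=\max_{\mathcal S\in\mathcal N(y)}\ \min_{\xi\in\mathcal S}\,w(y+\xi),\qquad w:\LL\to[-\infty,\infty].
\]
\end{definition}

The family $\mathcal N(y)$ is finite and nonempty, and depends only on $y$ modulo $\ZZ^n$.

\begin{proposition}\label{sandwich}
The members of $\mathcal N(y)$ are nonempty. If $u$ is an $f$-subsolution, $v$ is an $(f+\delta)$-supersolution and $k\ge1$, then on $\LL$
\[
u^{[r]}(\cdot,k)\le\Phi^k\big[u^{[r/2]}(\cdot,0)\big],\qquad
v_{[r]}(\cdot,k)\ge\Phi^k\big[v_{[r/2]}(\cdot,0)\big].
\]
\end{proposition}

\begin{proof}
By iteration it suffices to take $k=1$. The first inequality holds because $\mathcal S_u\in\mathcal N(y)$.

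Now take any $\mathcal S_u\in\mathcal N(y)$ and any $v$. Let $z_1$ maximize $u(\cdot,1)$ over $\overline B_r(y)$, and let $z_1'$ minimize $v(\cdot,1)$ there. Take $z_0,z_0'$ from Proposition \ref{LCP}, and a point $y+\xi\in\LL$ within $r/8$ of $z_0$. Then $|\xi|\le R$ and $z_0,z_0'\in\overline B_{r/2}(y+\xi)$. Hence $\xi\in\mathcal S_u$ and $v_{[r/2]}(y+\xi,0)\le v_{[r]}(y,1)$. This proves the second inequality. Taking $v$ constant shows that $\mathcal S_u\neq\emptyset$.
\end{proof}

The operator $\Phi$ is monotone and commutes with nondecreasing maps of $[-\infty,\infty]$. In particular,
\begin{equation}\label{levels}
\{w>\mu\}\subset\{w'>\mu'\}\quad\Longrightarrow\quad\{\Phi w>\mu\}\subset\{\Phi w'>\mu'\}.
\end{equation}

\section{Comparison between scales}\label{sec:scales}

\subsection{The value of the game}
In this section $u_0$ is $1$-Lipschitz. For functions on $\RR^n\times\LL$ put
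\[
\Phi^\e W(x,y):=\max_{\mathcal S\in\mathcal N(y)}\ \min_{\xi\in\mathcal S}\,W(x+\e\xi,y+\xi).
\]
Define $W^\e(x,y,t)$ by $W^\e=(1-t/\e)u_0+(t/\e)\Phi^\e u_0$ for $0\le t\le\e$, and by
\begin{equation}\label{DPP}
W^\e(\cdot,\cdot,t)=\Phi^\e W^\e(\cdot,\cdot,t-\e)\quad\text{for }t\ge\e .
\end{equation}
Then $W^\e$ is periodic in $y$, $1$-Lipschitz in $x$ and $R$-Lipschitz in $t$. Moreover
\[
W^\e(x,y,k\e)=\Phi^k[u_0(x+\e(\cdot-y))](y).
\]

\begin{proposition}\label{twoscales}
If $0<\e,\e'\le\bar\e$, then
\[
|W^\e-W^{\e'}|(x,y,t)\le425\,R\,(N\bar\e)^{1/3}t^{2/3}.
\]
\end{proposition}

\begin{proof}
\step1 We use the variable $X=(x,\tau)$ with $\tau=Rt$, and write $w(X,y)$ and $w'(X,y)$ for $W^\e$ and $W^{\e'}$. Both are $2$-Lipschitz in $X$, and
\begin{equation}\label{trivial}
w(X,y)-w'(X',y)\le2\tau+2|X-X'| .
\end{equation}
In \eqref{DPP}, a move $\xi$ displaces $X$ by $\e\zeta$ for $w$ and by $\e'\zeta$ for $w'$. Here $\zeta:=(\xi,-R)$, so $|\zeta|\le2R$. Fix $T>0$ and set
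\[
\ell:=R\bar\e,\qquad\alpha:=(N\ell)^{1/3}T^{2/3},\qquad\gamma:=\frac{200\alpha}T,\qquad\text{so that}\quad N\ell=\frac{\alpha\gamma^2}{40000}.
\]
By symmetry it suffices to show that $w-w'\le425\alpha$ at $\tau=T$. If $\gamma>1$ this follows from \eqref{trivial}, so assume $\gamma\le1$. Put $\widetilde w:=w-\gamma(\tau+\tau^2/T)$ and
\[
\mathcal M:=\sup_{X,X',y}\Big\{\widetilde w(X,y)-w'(X',y)-\frac{|X-X'|^2}{2\alpha}\Big\}<\infty .
\]
Since $2\gamma T=400\alpha$, it is enough to prove that $\mathcal M\le25\alpha$.

Choose $(X_0,X_0',y_0)$ at which the supremum is attained up to $\ell$, and let $P:=(X_0-X_0')/\alpha$. Comparison with the point $(X_0,X_0,y_0)$ gives $|P|^2/2\le2|P|+\ell/\alpha$, so $|P|\le5$. If the time coordinate $\tau_0$ of $X_0$ is at most $7\alpha$, then \eqref{trivial} gives $\mathcal M\le\ell+24\alpha\le25\alpha$. We assume $\tau_0>7\alpha$ and derive a contradiction.

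\step2 Define periodic functions on $\LL$ by
\begin{align*}
a(y)&:=\max_\Delta\Big\{\widetilde w(X_0+\Delta,y)-P\cdot\Delta-\frac2\alpha|\Delta|^2\Big\},\\
b(y)&:=\min_{\Delta'}\Big\{w'(X_0'+\Delta',y)-P\cdot\Delta'+\frac2\alpha|\Delta'|^2\Big\},
\end{align*}
where the time coordinates are kept nonnegative. Let $\Delta(y)$ and $\Delta'(y)$ be optimal, and put
\[
d(y):=\mathcal M+\frac{|X_0-X_0'|^2}{2\alpha}+b(y)-a(y).
\]
Evaluate the expression defining $\mathcal M$ at $(X_0+\Delta(y),X_0'+\Delta'(y),y)$, and use $|\Delta-\Delta'|^2\le2|\Delta|^2+2|\Delta'|^2$. This gives the first inequality below. The choice $\Delta=\Delta'=0$ in $a(y_0)$ and $b(y_0)$ gives the second:
\begin{equation}\label{defect}
|\Delta(y)|^2+|\Delta'(y)|^2\le\alpha\,d(y),\qquad d(y_0)\le\ell .
\end{equation}

\step3 We claim that if $d(y)\le12N\ell$, then there is a move $\xi$ with
\begin{equation}\label{move}
a(y+\xi)-a(y)\ge\e\Big(\frac{2\gamma R}3-P\cdot\zeta\Big),\qquad
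b(y+\xi)-b(y)\le\e'\Big(\frac{\gamma R}3-P\cdot\zeta\Big).
\end{equation}
By \eqref{defect}, $\Delta=\Delta(y)$ and $\Delta'=\Delta'(y)$ have length at most $\alpha\gamma/50$. The points $X:=X_0+\Delta$ and $X':=X_0'+\Delta'$ therefore have time coordinates larger than $\ell$, and \eqref{DPP} holds at both. Let $\mathcal S\in\mathcal N(y)$ be optimal for $w$ at $(X,y)$. Let $\xi\in\mathcal S$ minimize $w'(X'+\e'\zeta,y+\xi)$. Then
\[
\widetilde w(X+\e\zeta,y+\xi)\ge\widetilde w(X,y)+\e\gamma R,\qquad w'(X'+\e'\zeta,y+\xi)\le w'(X',y).
\]
Moreover
\[
\frac2\alpha\big(|\Delta+\e\zeta|^2-|\Delta|^2\big)\le\frac{4R\e}\alpha\Big(\frac{\alpha\gamma}{25}+2\ell\Big)\le\frac{\e\gamma R}3 ,
\]
and the same holds for $\Delta'$ and $\e'$. Testing $a(y+\xi)$ with $\Delta+\e\zeta$, and $b(y+\xi)$ with $\Delta'+\e'\zeta$, proves \eqref{move}.

\step4 By \eqref{move}, $d(y+\xi)-d(y)\le\ell/3+10R|\e-\e'|\le11\ell$. Starting from $y_0$ we can thus apply Step 3 $N$ times, obtaining points $y_{j+1}=y_j+\xi_j$ with $d(y_j)\le(1+11j)\ell$. Two of the points $y_0,\dots,y_N$ agree modulo $\ZZ^n$, say $y_i$ and $y_k$ with $i<k$. Sum \eqref{move} over $i\le j<k$. Both left sides vanish, and so
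\[
\frac{2\gamma R}3(k-i)\le\sum_{j=i}^{k-1}P\cdot\zeta_j\le\frac{\gamma R}3(k-i).
\]
This is a contradiction.
\end{proof}

\subsection{The flow}

\begin{proposition}[Comparison between scales]\label{key}
Let $0<\delta\le1$, $0<\e,\e'\le\bar\e$ and $|y-y'|\le r/2$. Then
\[
U_f^\e(x,y,t)\le U_{f+\delta}^{\e'}(x,y',t)+C\delta^{-2-n/3}\big(\bar\e^{1/3}t^{2/3}+\bar\e\big).
\]
\end{proposition}

\begin{proof}
We may assume $t>0$. Choose $\bar y\in\LL$ with $y,y'\in\overline B_r(\bar y)$, and let $k:=\lceil t/\e\rceil$. The $f$-solution $u(z,s):=U_f^\e(x+\e(z-\bar y),z,\e s)$ has the $\e$-Lipschitz initial datum $u_0(x+\e(z-\bar y))$. By Proposition \ref{sandwich}, $u(y,k)\le W^\e(x,\bar y,k\e)+\e$. Lemma \ref{basic}(iii) then gives
\[
U_f^\e(x,y,t)\le W^\e(x,\bar y,t)+CR\e .
\]
In the same way $U_{f+\delta}^{\e'}(x,y',t)\ge W^{\e'}(x,\bar y,t)-CR\e'$. Now apply Proposition \ref{twoscales}, with $R=C\delta^{-2}$ and $N\le C\delta^{-n}$.
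\end{proof}

\section{Homogenization}\label{sec:hom}

\begin{definition}
For $u_0\in\UC(\RR^n)$ define, pointwise in $(x,y,t)$,
\[
\widetilde U_f:=\limsup_{\e\to0}U_f^\e,\qquad U_f^\pm:=\lim_{\delta\downarrow0}\widetilde U_{f\pm\delta},\qquad U_f:=U_f^+ .
\]
\end{definition}

These functions equal $u_0$ at $t=0$ and have the modulus $\omega$ in $(x,t)$. By monotonicity in $f$,
\begin{equation}\label{order}
U_f^-\le U_f^+\le U_{f'}^-\qquad\text{for }f<f'.
\end{equation}

\begin{proposition}\label{limits}
Let $0<\delta\le1$ and $|y-y'|\le r/2$. Then
\begin{equation}\label{squeeze}
\widetilde U_{f-\delta}(x,y',t)-E\le U_f^\e(x,y,t)\le\widetilde U_{f+\delta}(x,y',t)+E,
\end{equation}
where $E=E(\e,\delta,t)\to0$ as $\e\to0$, locally uniformly in $t$. For Lipschitz $u_0$ one may take $E=C\Lip(u_0)\delta^{-2-n/3}(\e^{1/3}t^{2/3}+\e)$. Furthermore
\begin{equation}\label{relaxed}
U_f^+(x,y,t)=\limsup U_{f'}^\e(x',y',t'),\qquad U_f^-(x,y,t)=\liminf U_{f'}^\e(x',y',t'),
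\end{equation}
as $(\e,f',x',y',t')\to(0,f,x,y,t)$. In particular $U_f^+$ is upper semicontinuous, $U_f^-$ is lower semicontinuous, and duality exchanges them.
\end{proposition}

\begin{proof}
For Lipschitz data, send one of the two scales to zero in Proposition \ref{key}. This gives \eqref{squeeze}, and uniform approximation extends it to general data.

By \eqref{squeeze}, applied with the force $f+\delta$, the upper limit in \eqref{relaxed} is at most $\widetilde U_{f+2\delta}(x,y,t)$ for every small $\delta$. Hence it is at most $U_f^+$. Likewise the lower limit is at least $U_f^-$. The opposite inequalities follow from the definition of $U_f^\pm$.
\end{proof}

\begin{definition}
A force $f$ is \emph{regular} for $u_0$ if, for every $(x,t)$, the functions $U_f^-(x,\cdot,t)$ and $U_f^+(x,\cdot,t)$ have the same integral, the same supremum and the same infimum over $\TT^n$.
\end{definition}

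\begin{lemma}\label{countable}
For each $u_0$, all but countably many forces are regular. Moreover, all but countably many forces are regular simultaneously for all $u_0$ that have a limit in $[-\infty,\infty]$ at infinity.
\end{lemma}

\begin{proof}
Fix $(x,t)$, and let $I$ be the integral, the supremum or the infimum in $y$. By \eqref{order} the open intervals $(I(U_f^-),I(U_f^+))$ are disjoint, so only countably many are nonempty. By continuity it suffices to consider rational $(x,t)$. This proves the first claim.

The maps $u_0\mapsto U_f^\pm$ are sup-norm contractions, so regularity of $f$ passes to uniform limits of data. The continuous functions with a finite limit at infinity form a separable space, so one countable set serves all of them. If $u_0\to-\infty$, then $\max\{u_0,-j\}$ is in this space for every $j$. Its limits are $\max\{U_f^\pm,-j\}$, and we let $j\to\infty$. The case $u_0\to+\infty$ is dual.
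\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\mathcal E$ be the exceptional set in Lemma \ref{countable}.

(a) For $f\notin\mathcal E$, the set $Y_0$ of those $y$ for which $U_f^-(\cdot,y,\cdot)=U_f^+(\cdot,y,\cdot)$ has full measure. By \eqref{relaxed}, $U_f^\e\to U_f$ uniformly on compact subsets of $\RR^n\times Y_0\times[0,\infty)$. Given $\eta>0$, choose a compact $Y_1\subset Y_0$ of measure at least $1-\eta$. In a fixed ball $B$, the points $x$ with $x/\e\notin Y_1$ have measure at most $2\eta|B|$ for small $\e$. Since $U_f^\e$ and $U_f$ are locally bounded uniformly in $\e$, the strong convergence follows. The weak limit is the average in $y$ because $U_f$ is continuous in $x$ uniformly in $y$.

(b) By \eqref{relaxed},
\[
\sup_yU_f^-\le\liminf_{\e\to0}\max_yU_f^\e\le\limsup_{\e\to0}\max_yU_f^\e\le\sup_yU_f^+ .
\]
The two ends agree. They equal $\esssup_yU_f$, since $U_f^-$ is lower semicontinuous and equals $U_f$ almost everywhere. By Lemma \ref{basic}(iii) the convergence is locally uniform, and $\max_yU_f^\e(x,y,t)$ differs from $\max_{x+\e[0,1]^n}u_f^\e(\cdot,t)$ by at most $\omega(C\e)$. The tail is dual.

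(c) Assume $\Lip(u_0)=1$. By \eqref{squeeze}, $|U_f^\e-U_f|\le\widetilde U_{f+\delta}-\widetilde U_{f-\delta}+E$ at each point. The function $f\mapsto\widetilde U_f(x,y,t)$ is nondecreasing and stays within $Ct$ of $u_0(x)$. Therefore, for $t\ge\e$,
\[
\int_{-\Lambda}^\Lambda|U_f^\e-U_f|(x,y,t)\,df\le Ct\delta+C\delta^{-2-n/3}\e^{1/3}t^{2/3}.
\]
Take $\delta=(\e/t)^{1/(n+9)}$ and $y=x/\e$.
\end{proof}

\section{Head and tail speeds between periodic sets}\label{sec:speeds}

\subsection{The effective system}
Fix $f$. For $\Pi\subset\RR^n$ and $\delta>0$ let
\begin{align*}
\Pi^{+\delta}(s)&:=\big\{S_s^{f+\delta}\big[(\delta-\dist(\cdot,\Pi))_+\big]>0\big\},\\
\Pi^{-\delta}(s)&:=\big\{S_s^{f-\delta}\big[-(\delta-\dist(\cdot,\Pi^c))_+\big]\ge0\big\}.
\end{align*}
These are the evolutions of $\Pi$ after both the set and the force have been increased, or decreased, by $\delta$.

\begin{definition}\label{def:H}
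Let $A\subset B$ be periodic sets and $p\in\RR^n$. The \emph{head Hamiltonian} $\overline H_{A,B}(p)\in[-\infty,\infty]$ is the infimum of those $\lambda\in\RR$ for which there is $\delta>0$ such that
\begin{equation}\label{head}
\big(A\cup(B\cap\{p\cdot z>\mu\})\big)^{+\delta}(k)\subset A\cup\{p\cdot z+\lambda k>\mu\}\quad\text{for all }\mu\in\RR
\end{equation}
holds for all large integers $k$. The \emph{tail Hamiltonian} $\underline H_{A,B}(p)$ is the supremum of those $\lambda$ for which, with the same quantifiers,
\[
\big(A\cup(B\cap\{p\cdot z\ge\mu\})\big)^{-\delta}(k)\supset B\cap\{p\cdot z+\lambda k\ge\mu\}.
\]
We add a superscript $f$ when the force needs to be specified.
\end{definition}

Duality turns $\underline H_{A,B}(p)$ into $-\overline H_{B^c,A^c}(-p)$.

\begin{remark}
The sequence $h_f(k):=\max_z(S_k^f[p\cdot z]-p\cdot z)$ is subadditive, and each term is continuous and nondecreasing in $f$. Hence
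\[
\overline H_{\emptyset,\RR^n}(p)=\inf_{\delta>0}\inf_k\frac{h_{f+\delta}(k)}k=\lim_{k\to\infty}\frac{h_f(k)}k .
\]
For positive forcing this is $\overline s(-\widehat p)|p|$, with the head speed of \cite{GK}. The same holds for the tail.
\end{remark}

\begin{definition}\label{def:sol}
Let $W:\RR^n\times\TT^n\times[0,\infty)\to\RR$ be uniformly continuous in $(x,t)$, uniformly in $y$, with $W(x,y,0)=u_0(x)$. We use the conventions $\sup\emptyset=-\infty$ and $\inf\emptyset=\infty$.
\begin{enumerate}
\item[(a)] $W$ is a \emph{subsolution} of \eqref{E} if the following hold.
\begin{enumerate}
\item[(i)] Each $W(x,\cdot,t)$ is a time-independent $f$-subsolution.
\item[(ii)] For all open periodic $A\subset B$, we have $\varphi_t\le\overline H_{A,B}(D\varphi)$ whenever $\varphi\in C^1$ touches $\overline W_A$ from above at a point with $t>0$ and $\overline W_A>\overline W_B$.
\end{enumerate}
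\item[(b)] $W$ is a \emph{supersolution} of \eqref{E} if the following hold.
\begin{enumerate}
\item[(i)] Each $W(x,\cdot,t)$ is a time-independent $f$-supersolution.
\item[(ii)] For all closed periodic $A\subset B$, we have $\varphi_t\ge\underline H_{A,B}(D\varphi)$ whenever $\varphi\in C^1$ touches $\underline W_B$ from below at a point with $t>0$ and $\underline W_B<\underline W_A$.
\end{enumerate}
\end{enumerate}
\end{definition}

\subsection{Existence}

\begin{proposition}\label{existence}
For every $f$, $U_f^+$ is a subsolution and $U_f^-$ is a supersolution of \eqref{E}.
\end{proposition}

\begin{proof}
By duality we need only consider $W:=U_f^+$. By \eqref{relaxed} and Lemma \ref{basic}, $W(x,z,t)$ is the upper relaxed limit of the $f'$-solutions $U_{f'}^\e(x+\e z,z,t+\e s)$ as $(\e,f')\to(0,f)$. This gives (i).

For (ii), let $\varphi$ touch $\overline W_A$ from above at $(x_0,t_0)$, and put $(p,\tau):=(D\varphi,\varphi_t)(x_0,t_0)$. After adding a constant we have $\overline W_B(x_0,t_0)<\overline W_A(x_0,t_0)=0$. Suppose that \eqref{head} holds with some $\lambda<\tau$ and some $\delta$, which we may take at most $1$. Let $\theta:=(\tau-\lambda)/4$, and let $R$ be given by Proposition \ref{LCP} for the forces $f+\delta/2$ and $f+\delta$.

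Choose $\sigma\in(0,t_0)$ so small that, for $|x-x_0|\le R\sigma$,
\[
\overline W_A(x,t_0-\sigma)\le p\cdot(x-x_0)-(\tau-\theta)\sigma,\qquad\overline W_B(x,t_0-\sigma)\le-3\theta\sigma .
\]
The sets $A^c$ and $B^c$ are compact in $\TT^n$. By \eqref{relaxed} there is therefore $\eta\in(0,\delta/2)$ such that, for small $\e$ and the same $x$,
\begin{equation}\label{before}
U_{f+\eta}^\e(x,y,t_0-\sigma)\le
\begin{cases}
p\cdot(x-x_0)-(\tau-2\theta)\sigma,&y\notin A,\\
-2\theta\sigma,&y\notin B.
\end{cases}
\end{equation}
Choose $y_0\notin A$ with $W(x_0,y_0,t_0)=0$. For a large integer $k$ let $\e:=\sigma/k$, and put
\[
u(z,s):=U_{f+\eta}^\e(x_0+\e(z-y_0),z,t_0-\sigma+\e s).
\]
By \eqref{squeeze} and $\widetilde U_{f+\eta/2}\ge W$, we have $u(y_0,k)>-\theta\sigma$. Next put
\[
\Pi:=A\cup\big(B\cap\{p\cdot z>p\cdot y_0+\lambda k\}\big),\qquad v(\cdot,s):=S_s^{f+\delta}\big[(\delta-\dist(\cdot,\Pi))_+\big].
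\]
By \eqref{head}, $v(y_0,k)\le0$. Proposition \ref{LCP} yields points $z,z'$ with $|z-y_0|\le Rk$, $|z-z'|<\delta$, $u(z,0)>-\theta\sigma$ and $\dist(z',\Pi)\ge\delta$. Thus $z\notin\Pi$. The second line of \eqref{before} shows that $z\in B$. It follows that $z\notin A$ and $\e p\cdot(z-y_0)\le\lambda\sigma$. The first line of \eqref{before} now gives $u(z,0)\le-2\theta\sigma$, a contradiction.
\end{proof}

\subsection{Uniqueness}
We use the following theorem of Kohlberg \cite{Kohlberg}. If $T:\RR^m\to\RR^m$ is piecewise affine, with finitely many pieces, and nonexpansive in some norm, then there are $v,\eta\in\RR^m$ with
\begin{equation}\label{halfline}
T(v+k\eta)=v+(k+1)\eta\quad\text{for all }k\ge0 .
\end{equation}
It lets us split a transition at a given point of the cell, so that the head of the slower part is no faster than the tail of the faster part. For $Z\subset\LL$, let $[Z]$ be the closed $r$-neighborhood of $Z$ in $\RR^n$.

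\begin{lemma}\label{split}
Let $\Phi$ be the game between the forces $f+\delta$ and $f+2\delta$. Let $\psi:\LL\to\RR$ be periodic with $\Phi\psi=\psi$ and $\psi(y_0)=0$, and let $p\in\RR^n$. Then there are $\lambda\in\RR$ and periodic sets $Z^\pm\subset\{\psi=0\}$, both containing $y_0$, such that the sets
\[
A:=[\{\psi<0\}\cup Z^-]^c,\quad B:=[\{\psi<0\}]^c,\quad A':=[\{\psi>0\}],\quad B':=[\{\psi>0\}\cup Z^+]
\]
satisfy, for all $q\in\RR^n$,
\[
\overline H^{\,f}_{A,B}(p+q)\le\lambda+R|q|,\qquad\underline H^{\,f+3\delta}_{A',B'}(p)\ge\lambda .
\]
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants independent of $k$ and $\mu$.

\step1 Put $\Phi_pv:=\Phi[p\cdot z+v]-p\cdot z$ and $Z:=\{\psi=0\}$. For a periodic $v:Z\to\RR$, let $\widehat v$ be its extension by $+\infty$ on $\{\psi>0\}$ and by $-\infty$ on $\{\psi<0\}$. Since $\widehat0$ is a nondecreasing function of $\psi$, it is fixed by $\Phi$. Hence $\Phi_p\widehat v=\widehat{Tv}$ for a map $T$ of $\RR^{Z/\ZZ^n}$ to itself. This map is piecewise affine and nonexpansive in the sup norm. Take $v,\eta$ from \eqref{halfline}, and define
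\[
\lambda:=\eta(y_0),\qquad Z^-:=\{\eta\le\lambda\},\qquad Z^+:=\{\eta\ge\lambda\}.
\]
Replace $v$ by $v+j\eta$ with $j$ large. Then, for every $k\ge0$, each value of $v+k\eta$ on $Z\setminus Z^-$ exceeds each value of $v+(k+1)\eta$ on $Z^-$ by more than $R|p|$.

Let $v_k$ be $\widehat{v+k\eta}$ with its values on $Z\setminus Z^-$ raised to $+\infty$. A max--min expression is unchanged if entries strictly larger than its value are raised. Therefore $\Phi_pv_k\le v_{k+1}$. With $\widetilde p:=p+q$ we obtain
\begin{equation}\label{planar}
\Phi^k[\widetilde p\cdot z+v_0]\le\widetilde p\cdot z+(\lambda+R|q|)k+C\quad\text{on }\{\psi<0\}\cup Z^- .
\end{equation}

\step2 Let $\Pi:=A\cup(B\cap\{\widetilde p\cdot z>\mu\})$ and $u(\cdot,s):=S_s^{f+r/2}[(r/2-\dist(\cdot,\Pi))_+]$. This is an $(f+\delta)$-subsolution. Suppose $z\in\LL$ and $u^{[r/2]}(z,0)>0$. Then $z$ is within $r$ of a point of $\Pi$. If that point is in $A$, then $v_0(z)=+\infty$. Otherwise $\psi(z)\ge0$ and $\widetilde p\cdot z>\mu-|\widetilde p|$. In both cases $\widetilde p\cdot z+v_0(z)>\mu-C$. By Proposition \ref{sandwich} and \eqref{levels},
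\[
\{u^{[r]}(\cdot,k)>0\}\subset\{\Phi^k[\widetilde p\cdot z+v_0]>\mu-C\}.
\]
Every $z'\notin A$ is within $r$ of $\{\psi<0\}\cup Z^-$. If in addition $u(z',k)>0$, then \eqref{planar} gives $\widetilde p\cdot z'+(\lambda+R|q|)k>\mu-C$. So every number larger than $\lambda+R|q|$ is admissible in \eqref{head}. This is the first inequality.

The second is dual to the first. Indeed, the operator $w\mapsto-\Phi(-w)$ satisfies Proposition \ref{sandwich} for the dual equation, and it satisfies \eqref{levels}. The argument above applies to it with $-\psi$, $-p$, $-v$ and $-\eta$.
\end{proof}

\begin{proposition}\label{comparison}
Let $W$ be a subsolution of \eqref{E} for the force $f$, and let $W'$ be a supersolution for the force $f+3\delta$, with $0<\delta\le1$ and the same $u_0$. Then $W\le W'$.
\end{proposition}

\begin{proof}
\step1 Let $\Phi$ be as in Lemma \ref{split}. For $X=(x,t)$ and $y\in\LL$ put
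\[
w(X,y):=\max_{\overline B_r(y)}W(x,\cdot,t),\qquad w'(X,y):=\min_{\overline B_r(y)}W'(x,\cdot,t).
\]
By Proposition \ref{sandwich}, $w(X,\cdot)\le\Phi w(X,\cdot)$ and $w'(X,\cdot)\ge\Phi w'(X,\cdot)$. It suffices to show that $w\le w'$. Suppose not, and maximize
\[
w(X,y)-w'(X',y)-\frac{|X-X'|^2}{2\alpha}-\theta(X),\qquad\theta(X):=\gamma(t+t^2)+\frac\gamma{2R}\sqrt{1+|x|^2}.
\]
Since $w(X,y)-w'(X',y)$ grows at most linearly in $t+|X-X'|$, the maximum is attained, say at $(X_0,X_0',y_0)$. For small $\gamma>0$ it has a positive lower bound independent of $\alpha$. By uniform continuity $|X_0-X_0'|\to0$ as $\alpha\to0$. Since the initial data agree, both time coordinates are positive for small $\alpha$.

Let $P=(p,\tau):=(X_0-X_0')/\alpha$, and set
\begin{align*}
\varphi(X)&:=w(X_0,y_0)+P\cdot(X-X_0)+|X-X_0|^2/\alpha+\theta(X)-\theta(X_0),\\
\varphi'(X')&:=w'(X_0',y_0)+P\cdot(X'-X_0')-|X'-X_0'|^2/\alpha .
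\end{align*}
Maximality gives
\[
a(y):=\sup_X\{w(X,y)-\varphi(X)\}\le b(y):=\inf_{X'}\{w'(X',y)-\varphi'(X')\},
\]
with $a(y_0)=b(y_0)=0$. Also $a\le\Phi a$ and $\Phi b\le b$. Thus $\Phi^ka$ increases to a periodic fixed point $\psi$ with $a\le\psi\le b$, and $\psi(y_0)=0$.

\step2 Apply Lemma \ref{split} to $\psi$, $y_0$ and $p$. The function $\overline W_A$ is the maximum of $w(\cdot,y)$ over $y\in\{\psi<0\}\cup Z^-$, and $\overline W_B$ is the maximum over $\{\psi<0\}$. Since $w\le\varphi+\psi$, the function $\varphi$ touches $\overline W_A$ from above at $X_0$, and $\overline W_B(X_0)<\overline W_A(X_0)$. Therefore
\[
\tau+\gamma\le\varphi_t(X_0)\le\overline H^{\,f}_{A,B}\big(p+D_x\theta(X_0)\big)\le\lambda+\gamma/2 .
\]
Similarly $w'\ge\varphi'+\psi$, so $\varphi'$ touches $\underline W'_{B'}$ from below at $X_0'$, where $\underline W'_{B'}<\underline W'_{A'}$. Hence $\tau\ge\underline H^{\,f+3\delta}_{A',B'}(p)\ge\lambda$. The two inequalities contradict each other.
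\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Propositions \ref{existence} and \ref{comparison}, every subsolution lies below $U_{f+3\delta}^-$ for all small $\delta$. It therefore lies below $U_f^+$, which is itself a subsolution. The statement on $U_f^-$ is dual. For regular $f$ the two agree for almost every $y$.
\end{proof}

\section{Positive forcing term}\label{sec:shape}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $u_0=-|x|$ and let $f$ be regular for $u_0$. By Theorem \ref{main1}(b), $\max_{x+\e[0,1]^n}u^\e(\cdot,t)$ converges locally uniformly to the continuous function $u^\star\le0$. By scaling, $u^\star$ is positively homogeneous of degree one in $(x,t)$. By Lemma \ref{basic}(iii), $u^\e(x,1)\le C-|x|$ for $\e\le1$. So
\begin{equation}\label{shape}
\mathcal K:=\{x:u^\star(x,1)=0\}
\end{equation}
is compact.

We have $\Omega_1(s)=\{S_s^fw\ge0\}$ with $w:=-\dist(\cdot,\Omega_1(0))$. Let $\overline B_{\rho_0}(z_0)\subset\Omega_1(0)$, where $\rho_0:=2(n-1)/m_0$. The function $\min\{0,\rho_0+m_0s/2-|z-z_0|\}$ is a subsolution that starts below $w$. Hence, with $C_1$ depending on $\Omega_1(0)$,
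\[
w\le C_1-|z|,\qquad S_s^fw\ge\min\{0,m_0s/2-C_1-|z|\}.
\]
Fix $\eta\in(0,1)$. Evolve the first inequality for a time $1/\e$. Take $s=\eta/\e$ in the second and evolve it for a time $(1-\eta)/\e$. For small $\e$ this gives
\[
\{u^\e(\cdot,1-\eta)\ge-m_0\eta/4\}\subset\e\,\Omega_1(1/\e)\subset\{u^\e(\cdot,1)\ge-C_1\e\}.
\]
By the second inclusion, the sets $\e\Omega_1(1/\e)$ are uniformly bounded and all their limit points lie in $\mathcal K$. On the other hand $u^\star(\cdot,1-\eta)=0$ on $(1-\eta)\mathcal K$. By the first inclusion, each point of $(1-\eta)\mathcal K$ is within $\sqrt n\,\e$ of $\e\Omega_1(1/\e)$ once $\e$ is small. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Nonhomogenization}\label{sec:non}

In this section $n=3$ and the period lattice is $10\ZZ^3$. Replacing $g$ by $10g(10\,\cdot)$ restores the lattice $\ZZ^3$. It multiplies $\e$ and $f$ by $10$, and divides $t$ by $10$.

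Lower bounds will use the usual first contact argument. If $u$ is a supersolution, the complement of $\{u>\mu\}$ cannot first touch a moving closed set at a point where that set is smooth and has normal velocity less than $-\kappa+g+f$. We call a moving surface with this property a \emph{strict subsolution}.

\subsection{Two families of tubes}
Let $d_1(z)$ and $d_2(z)$ be the distances from $z$ to the two families of lines
\[
\{z_2\in10\ZZ,\ z_3\in10\ZZ-1\},\qquad\{z_1\in10\ZZ,\ z_3\in10\ZZ+1\}.
\]
Then $d_1+d_2\ge2$. The set $T_i:=\{d_i<1\}$ is a union of tubes parallel to $e_i$. The sets $T_1$ and $T_2$ are disjoint, and their closures touch at the points of $10\ZZ^3$.

Given $K\ge9$, fix a Lipschitz $G:[0,1]\to[1,K]$ with $G=K$ on $[0,\frac14]$, $G(d)\ge1/d$ on $[\frac14,\frac12]$ and $G(d)=1/d$ on $[\frac12,1]$. Given $\lambda\ge1$ and $\eta\in(0,\frac14)$, let $\mathcal P$ be the set of $\lambda$-Lipschitz functions $\phi:[0,1]\to[0,\eta]$ with $\phi(0)=0$. It is complete in the sup norm. For $\phi\in\mathcal P$ define
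\[
g_\phi:=\begin{cases}G(d_i)+\phi(1-d_i)&\text{in }T_i,\quad i=1,2,\\1&\text{elsewhere.}\end{cases}
\]
This function is Lipschitz, periodic and at least $1$. It is invariant under $z_1\mapsto-z_1$, and under the map $(z_1,z_2,z_3)\mapsto(z_2,z_1,-z_3)$, which exchanges $T_1$ and $T_2$.

The next lemma says that fast motion in the direction $e_i$ is confined to $T_i$. Barriers that blow up along a cylinder go back to the example of \cite{CM}; see also \cite[Section 8]{GK}.

\begin{lemma}\label{barrier}
There is an absolute constant $c_*$ such that the following holds for all $K$ and $\lambda$, provided $\eta=\eta(K,\lambda)$ is small. Let $\phi\in\mathcal P$ vanish near $0$, let $g+f\le g_\phi$, and let $u_0=-|x-\bar x|$. Then for $i=1,2$,
\[
u^\e(x,t)\le c_*t-|x_i-\bar x_i|+C_\phi\e\qquad\text{whenever }x/\e\notin T_i .
\]
\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants.

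\step1 Let $b:=\sqrt{2\eta}$. There is a smooth $\chi(z_1)$ such that $\chi-z_1$ is $10$-periodic and
\[
|\chi-z_1|+|\chi'|\le C,\quad\chi''\ge-C,\quad|\chi'|\le1/K\text{ on }[-1,1],\quad\chi''\ge2\lambda\text{ on }[-b,b].
\]
To construct it, start from a fixed function that satisfies the first two conditions and is constant on $[-1,1]$. Let $\beta$ be a periodic bump with values in $[0,3\lambda]$, equal to $3\lambda$ on $[-b,b]$ and supported in $[-2b,2b]+10\ZZ$. Add the periodic function of mean zero whose second derivative is $\beta$ minus its mean. The mean of $\beta$ and the $C^1$ norm of the added function are $O(\lambda b)$, so all four conditions hold for small $\eta$.

Fix a smooth nonincreasing $\zeta$ with $\zeta(v)=-\log v$ on $(0,\frac14]$ and $\zeta=0$ on $[\frac12,\infty)$. Let $\phi=0$ on $[0,v_0]$, where $0<v_0\le\frac12$. Put $v:=d_1-1+v_0$ and
\[
w(z):=\zeta(v)-\chi(z_1)\quad\text{in }\{v>0\}.
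\]

\step2 We claim that $\mathscr F(D^2w,Dw,z)\le C$ for the forcing $g_\phi$. Where $Dw=0$ we have $v>\frac14$ and $D^2w\le CI$, which suffices. Elsewhere, cylindrical coordinates give
\[
\mathscr F\le\Big(g_\phi-\frac1{d_1}\Big)|\zeta'|-\frac{\chi''\zeta'^2}{\zeta'^2+\chi'^2}+\frac{\zeta''\chi'^2}{\zeta'^2+\chi'^2}+g_\phi|\chi'| .
\]
The second term is at most $C$. So is the third, because $\zeta''=\zeta'^2$ for $v\le\frac14$. So is the fourth, because in $\{v>0\}$ we have $g_\phi\le3$ except in $\{d_2<\frac12\}$, where $|\chi'|\le1/K$.

The first term vanishes unless $d_1\ge1$ and $v\le\frac12$. In that region $1-d_2\le d_1-1\le v$, and hence
\[
g_\phi-1/d_1\le3v+\min\{\lambda v,\eta\}\one_{T_2}.
\]
Since $|\zeta'|\le C/v$, the first term is at most $C$ outside $T_2\cap\{v<\eta\}$. On this set it is at most $3+\lambda$. There, after a lattice translation, $0<z_3<\eta$ and $z_1^2+(1-z_3)^2<1$, so $|z_1|<b$. Also $|\zeta'|\ge1/\eta\ge|\chi'|$. The second term is therefore at most $-\lambda$ on this set, and the claim follows.

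\step3 Let $c_*$ be the constant in the claim. The function $c_*s+w$ is a supersolution in $\{v>0\}$ and tends to $+\infty$ as $v\to0$. Let $\bar z:=\bar x/\e$. Then $\min\{0,c_*s+w+\bar z_1+C\}$, extended by zero, is a supersolution in $\RR^3$. It starts above $-|z-\bar z|$. Outside $T_1$ we have $\zeta(v)\le\zeta(v_0)$. Comparison and scaling give $u^\e\le c_*t-(x_1-\bar x_1)+C_\phi\e$ for $x/\e\notin T_1$. The symmetries of $g_\phi$ give the remaining bounds.
\end{proof}

We now fix the parameters:
\[
D:=8c_*+5,\qquad\sigma:=5(D+1),\qquad K:=\sigma+9,\qquad\lambda:=\sigma^2,
\]
and $\eta$ as in Lemma \ref{barrier}. Suppose that $g+f\ge K-\frac12$ on $\{d_i\le\frac14\}$. A ball of radius $\frac14$ has curvature $8$. It is therefore a strict subsolution when its center moves along an axis of $T_i$ with speed $\sigma$.

\subsection{The head obeys no closed equation}

\begin{proof}[Proof of Theorem \ref{main4}(a)]
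Let $g_0$ correspond to $\phi=0$. Choose a smooth periodic $g$ with $g_0-\frac12\le g\le g_0-\frac14$, and let $0\le f\le\frac14$. Every point $x$ is within $10\e$ of an axis of $\e T_i$. The moving balls show that, for every initial datum,
\begin{equation}\label{fast}
u^\star(x+\sigma te_i,t)\ge u_0(x),\qquad i=1,2 .
\end{equation}
Now take $u_0=-|x|$ and $x_*:=\frac\sigma2(e_1+e_2)$. No point lies in both $T_1$ and $T_2$, so Lemma \ref{barrier} gives
\[
u^\star(x,t)\le c_*t-\min\{|x_1|,|x_2|\},\qquad\text{and hence}\qquad u^\star(x_*,1)<0 .
\]
By \eqref{shape} and \eqref{fast}, $\mathcal K$ contains $\sigma e_1$ and $\sigma e_2$ but not their midpoint $x_*$.

Next, $u^\star(\frac\sigma2e_1,\frac12)=0$. If the evolution is restarted from the datum $u^\star(\cdot,\frac12)$, then by \eqref{fast} the new head is nonnegative at $x_*$ after a time $\frac12$. So the semigroup property fails.

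Finally, \eqref{fast} for linear data gives $\overline s(-\widehat p)|p|\ge-\sigma p_i$ for $i=1,2$, and so $\overline s(-\widehat p)|p|\ge-p\cdot x_*$. Thus $u_0(x-tx_*)$ is a subsolution of $u_t=\overline s(-\widehat{Du})|Du|$. The solution of this equation is therefore nonnegative at $(x_*,1)$, and it differs from $u^\star$.
\end{proof}

\subsection{Failure of convergence}
From now on $f=0$, $g=g_\phi$ and
\[
u_0(x):=\max\{-|x+De_1|,\ -|x+De_2|,\ -2\}.
\]
The source at $-De_i$ sends fingers along $T_i$, and the two families of fingers cross near the origin. Whether they touch there depends on the behavior of $\phi$ arbitrarily close to $0$. Let $J(\e,\phi)$ be the average of $u^\e(\cdot,4)$ over $B_{1/5}$.

\begin{lemma}\label{low}
If $\phi$ vanishes near $0$, then $\limsup_{\e\to0}J(\e,\phi)\le-9/5$.
\end{lemma}

\begin{proof}
Let $u_j$ be the solution with datum $-|x+De_j|$, $j=1,2$. Each point $x/\e$ lies outside some $T_i$. Lemma \ref{barrier} gives $u_1+u_2\le8c_*-D+2C_\phi\e<-4$ for $t\le4$ and small $\e$. So near each point $\max\{u_1,u_2,-2\}$ equals one of the solutions $\max\{u_j,-2\}$. By uniqueness it equals $u^\e$ for $t\le4$.

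By Lemma \ref{barrier} again, $u^\e(x,4)=-2$ when $|x|\le1$ and $x/\e\notin T_1\cup T_2$. The tubes have volume fraction $2\pi/100<1/10$, and $u^\e\le0$ everywhere. The claim follows.
\end{proof}

\begin{lemma}\label{high}
If $\phi>0$ on $(0,1]$ and $\phi(v)=\lambda v$ near $0$, then $\liminf_{\e\to0}J(\e,\phi)\ge-1$.
\end{lemma}

\begin{proof}
Let $\Omega(s):=\{z:u^\e(\e z,\e s)>-1\}$, with $\e$ small. The set $\Omega(0)$ consists of two balls of radius $1/\e$. Fixed balls of radius larger than $2$ are strict subsolutions, so $\Omega(0)\subset\Omega(s)$ for all $s$. Each barrier below can therefore be started at any later time, and what it covers stays covered. In the formulas, $s$ is counted from the start of the barrier.

Fix $\theta>0$ with $4\sigma\theta\le1$ and $\phi(v)=\lambda v$ on $[0,4\theta]$. Consider a tube of $T_1$ whose axis is within $1/(2\e)$ of the $z_1$-axis. Let $\xi:=z_1+D/\e$ and $X:=4(D+1)/\e$. A surface of revolution $d_1=\rho(\xi,s)$ about this axis is a strict subsolution wherever
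\begin{equation}\label{revolution}
\rho_s<\frac{\rho_{\xi\xi}}{1+\rho_\xi^2}+g_\phi-\frac1\rho .
\end{equation}

\step1 \emph{The tube is almost filled.} By the moving balls, $\Omega$ contains the part $\{d_1\le\frac14,\ |\xi|\le\sigma/\e\}$ of the tube from time $1/\e$ on. Let $m:=\min_{[\theta,3/4]}\phi>0$. The surfaces
\[
\rho=\tfrac14+\tfrac m2s-\tfrac m8(\xi-\xi_0)^2,\qquad 0\le\xi_0\le X,
\]
satisfy \eqref{revolution} where $\frac14\le\rho\le1-\theta$. They reach the radius $1-\theta$ within a time, and over a length, independent of $\e$. So $\Omega$ contains $\{d_1\le1-\theta,\ 0\le\xi\le X\}$ from time $2/\e$ on.

\step2 \emph{The front passes the wall of the tube.} For $0\le\xi\le X$ let $\rho:=1+P-Q_1-Q_2$, where
\[
P:=\theta e^{-2\sigma\xi},\qquad Q_1:=2\theta e^{-\lambda s/2},\qquad Q_2:=2\theta e^{-\sigma(X-\xi)} .
\]
Then $\rho\le1-\theta$ when $s=0$ or $\xi=X$, and the cross section at $\xi=0$ lies in $\Omega(0)$. Also $|\rho_\xi|\le1$ and $\rho\ge1-4\theta$. On the surface $g_\phi-1/\rho\ge\lambda(1-\rho)$; for $\rho\ge1$ this holds because $g_\phi\ge1$. The right side of \eqref{revolution} is thus at least
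\[
2\lambda P-\lambda Q_2+\lambda(Q_1+Q_2-P)=\lambda P+\lambda Q_1>\tfrac\lambda2Q_1=\rho_s .
\]
For $s=1/\e$ and $\xi\le(D+1)/\e$ we have
\[
P\ge\theta e^{-2\lambda/(5\e)},\qquad Q_1=2\theta e^{-\lambda/(2\e)},\qquad Q_2\le2\theta e^{-3\lambda/(5\e)},
\]
so $\rho>1$. The same argument applies to $T_2$. Hence $\Omega$ contains $(\overline T_1\cup\overline T_2)\cap B_{1/(3\e)}$ from time $3/\e$ on.

\step3 \emph{A neck opens at each point of tangency.} Translate a point of $10\ZZ^3\cap B_{1/(4\e)}$ to the origin, and write $z'=(z_1,z_2)$. In the box $\{|z'|\le\frac1{10},\ |z_3|\le\frac12\}$, the complement of $\overline T_1\cup\overline T_2$ lies in the cusp $\{|z_3|<|z'|^2\}$. By Step 2, so does the complement of $\Omega$. Let
\[
\varphi:=s/2-|z'|^2+2z_3^2,\qquad0\le s\le1/100 .
\]
In the cusp, $\varphi<0$ when $s=0$ or $|z'|=\frac1{10}$. There also $D\varphi\ne0$, and the third component $\nu_3$ of $\widehat{D\varphi}$ satisfies $|\nu_3|\le2|z'|\le\frac15$. Thus
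\[
\mathscr F(D^2\varphi,D\varphi,z)\ge2-6\nu_3^2>\varphi_s .
\]
So the complement of $\Omega$ never meets $\{\varphi\ge0\}$ in the box. In particular $\Omega\supset B_{1/20}$ from time $3/\e+1$ on.

\step4 \emph{The whole cell is filled.} Fix $|x|\le\frac15$, and let $v(y)$ be the lower limit of $U^\e_0(x',y',t')$ as $(\e,x',y',t')\to(0,x,y,4)$. By Lemma \ref{basic}, $v$ is a periodic time-independent supersolution. By Steps 2 and 3, $v\ge-1$ on $T_1\cup B_{1/20}$. Fix $\mu<-1$ and let $A:=\{v>\mu\}$.

Consider the tube of $T_1$ whose boundary contains the origin. Modulo the period, this boundary is a flat torus. Choose a smooth positive function $h$ on it with $\Delta h=1$ outside $B_{1/40}$. For small $\tau>0$ consider the surfaces
\[
d_1=1+\tau(h-\vartheta),\qquad0\le\vartheta\le1+\max h .
\]
Over $B_{1/40}$ they lie in $B_{1/20}\subset A$. Elsewhere they are strict subsolutions, because
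\[
-\kappa+g_\phi=g_\phi-1/d_1+\tau\Delta h+O(\tau^2)>0 .
\]
The surface with the largest $\vartheta$ lies in $T_1\subset A$. Decreasing $\vartheta$ to $0$ shows that $A$ contains a solid cylinder of radius larger than $1$. All coaxial cylinders of larger radius are strict subsolutions, since $g_\phi\ge1$. Hence $A=\RR^3$.

It follows that $v\ge-1$ for every $|x|\le\frac15$. Therefore $\liminf_{\e\to0}\min_{|x|\le1/5}u^\e(x,4)\ge-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}(b)]
For $\phi\in\mathcal P$ and small $\theta>0$, the functions $(\phi-\theta)_+$ and $\max\{\phi,\min\{\lambda v,\theta\}\}$ belong to $\mathcal P$ and are within $\theta$ of $\phi$. They satisfy the hypotheses of Lemma \ref{low} and Lemma \ref{high}, respectively. For fixed $\e$, the map $\phi\mapsto J(\e,\phi)$ is continuous, by the stability of viscosity solutions. So for each $j\ge1$ the sets
\[
\{\phi:\ J(\e,\phi)<-\tfrac74\text{ for some }\e<1/j\},\qquad\{\phi:\ J(\e,\phi)>-\tfrac54\text{ for some }\e<1/j\}
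\]
are open and dense in $\mathcal P$. By Baire's theorem some $\phi$ lies in all of them, and then $J(\e,\phi)$ has no limit as $\e\to0$. The functions $u^\e(\cdot,4)$ are uniformly bounded, so they cannot converge in the sense of distributions.
\end{proof}

\section{Appendix}

\subsection{Proof of the local comparison principle}
By iteration it suffices to prove Proposition \ref{LCP} for $k=1$. Let $L:=\Lip(g)$ and $R_0:=R-1$, which we take to be at least $5$. The functions
\[
\widetilde u:=\one_{\{u\ge u(z_1,1)\}},\qquad\widetilde v:=-\one_{\{v\le v(z_1',1)\}}
\]
are an $f$-subsolution and an $(f+\delta)$-supersolution. Suppose that the required points $z_0,z_0'$ do not exist.

\step1 For $0\le s<2$ let $\rho(s):=re^{3s}/4$ and
\[
\Theta(z,z',s):=\frac{|z-z'|^4}{\rho(s)^4}+\chi(z)+\frac1{4(2-s)},\qquad\chi(z):=\frac{\sqrt{1+|z-z_1|^2}}{R_0}.
\]
Since $\rho(1)\ge5r$, we have $\Theta(z_1,z_1',1)<\frac12$. So $\widetilde u(z,s)-\widetilde v(z',s)-\Theta$ has a maximum larger than $\frac32$, attained at some $(z,z',s)$. At this point $\widetilde u=1$, $\widetilde v=-1$ and $\Theta<\frac12$. Thus $d:=|z-z'|<\rho(s)$ and $|z-z_1|<R_0$. By our assumption, $s>0$.

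\step2 Let $p:=4d^2(z-z')/\rho^4$ and $q:=D\chi(z)$. Both $|q|$ and $\|D^2\chi\|$ are at most $1/R_0$. Apply the parabolic theorem of sums \cite[Theorem 8.3]{CIL} to $\widetilde u-\chi$ and $\widetilde v$. It gives numbers $a,b$ and matrices $X,Y$ with
\[
a-b=\Theta_s\ge\tfrac1{16}-3d|p|,\qquad X\xi\cdot\xi-Y\xi'\cdot\xi'\le24d^2\rho^{-4}|\xi-\xi'|^2\quad\text{for all }\xi,\xi' .
\]
Write $P_e:=I-e\otimes e$. The two viscosity inequalities are
\[
a\le\tr\{P_e(X+D^2\chi)\}+(g(z)+f)|p+q|,\qquad b\ge\tr\{P_{e'}Y\}+(g(z')+f+\delta)|p| .
\]
Here $e$ and $e'$ are unit vectors with $p+q=|p+q|e$ and $p=|p|e'$. When a gradient vanishes, the unit vector is one that realizes the envelope of $\mathscr F$.

\step3 Let $\vartheta$ be the angle between $e$ and $e'$. The distance from $p$ to the line $\RR e$ is $|p|\sin\vartheta$, and it is at most $|q|$. Apply the matrix inequality to $\xi=P_ee_i$ and $\xi'=P_{e'}e_i$, and sum over $i$. Since $|p|=4d^3\rho^{-4}$, we obtain
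\[
\tr\{P_eX\}-\tr\{P_{e'}Y\}\le48d^2\rho^{-4}\sin^2\vartheta\le48\rho^{-4/3}(|p|\sin\vartheta)^{2/3}\le48(R_0\rho^2)^{-2/3}.
\]
Subtracting the viscosity inequalities now gives
\[
\frac1{16}\le48\Big(\frac{R_0r^2}{16}\Big)^{-2/3}+\frac C{R_0}+\big((3+L)d-\delta\big)|p| .
\]
We have $d\le e^6r/4$, so the last term is nonpositive if $r=c\delta$ with $c$ small. The other two terms add up to less than $\frac1{16}$ if $R=C\delta^{-2}$ with $C$ large. This contradiction proves Proposition \ref{LCP}.\qed

\begin{thebibliography}{99}

\bibitem{Allaire} G. Allaire, \emph{Homogenization and two-scale convergence}, SIAM J. Math. Anal. 23 (1992), 1482--1518.

\bibitem{AC} S. Armstrong and P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions}, J. Eur. Math. Soc. 20 (2018), 797--864.

\bibitem{CM} L. A. Caffarelli and R. Monneau, \emph{Counter-example in three dimension and homogenization of geometric motions in two dimension}, Arch. Ration. Mech. Anal. 212 (2014), 503--574.

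\bibitem{CDI} I. Capuzzo-Dolcetta and H. Ishii, \emph{On the rate of convergence in homogenization of Hamilton--Jacobi equations}, Indiana Univ. Math. J. 50 (2001), 1113--1129.

\bibitem{CLS} P. Cardaliaguet, P.-L. Lions and P. E. Souganidis, \emph{A discussion about the homogenization of moving interfaces}, J. Math. Pures Appl. 91 (2009), 339--363.

\bibitem{CN} A. Cesaroni and M. Novaga, \emph{Long-time behavior of the mean curvature flow with periodic forcing}, Comm. Partial Differential Equations 38 (2013), 780--801.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DKY} N. Dirr, G. Karali and N. K. Yip, \emph{Pulsating wave for mean curvature flow in inhomogeneous medium}, European J. Appl. Math. 19 (2008), 661--699.

\bibitem{DGM} A. Ducrot, T. Giletti and H. Matano, \emph{Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations}, Trans. Amer. Math. Soc. 366 (2014), 5541--5566.

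\bibitem{EM} A. Ehrenfeucht and J. Mycielski, \emph{Positional strategies for mean payoff games}, Internat. J. Game Theory 8 (1979), 109--113.

\bibitem{Feldman} W. M. Feldman, \emph{Mean curvature flow with positive random forcing in 2-d}, arXiv:1911.00488.

\bibitem{FI} J. Fischer and J. Ingmanns, \emph{Quantitative homogenization of forced geometric motions through random fields of obstacles}, arXiv:2603.12179.

\bibitem{GT} P. G\'acs and I. T\"orm\"a, \emph{Stable multi-level monotonic eroders}, arXiv:1809.09503.

\bibitem{GK} H. Gao and I. Kim, \emph{Head and tail speeds of mean curvature flow with forcing}, Arch. Ration. Mech. Anal. 235 (2020), 287--354; arXiv:1809.09343.

\bibitem{Giga} Y. Giga, \emph{Surface Evolution Equations: A Level Set Approach}, Birkh\"auser, Basel, 2006.

\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991), 443--470.

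\bibitem{GR} T. Giletti and L. Rossi, \emph{Stability of propagating terraces in spatially periodic multistable equations in $\RR^N$}, arXiv:2503.07128.

\bibitem{Jang} J. Jang, \emph{Periodic homogenization of geometric equations without perturbed correctors}, arXiv:2401.07949.

\bibitem{Kohlberg} E. Kohlberg, \emph{Invariant half-lines of nonexpansive piecewise-linear transformations}, Math. Oper. Res. 5 (1980), 366--372.

\bibitem{KS} R. V. Kohn and S. Serfaty, \emph{A deterministic-control-based approach to motion by curvature}, Comm. Pure Appl. Math. 59 (2006), 344--407.

\bibitem{LS} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 667--677.

\end{thebibliography}

\end{document}
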